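\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On almost commuting Hamiltonians: Dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every symplectic manifold of dimension at least four carries
pairs of functions with values in $[0,1]$ whose Poisson bracket is arbitrarily
small, and whose uniform distance from the commuting pairs is $1/2$, the
largest possible value. So Zapolsky's approximation theorem for surfaces fails
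on every manifold of higher dimension. We also give examples among Tonelli
Hamiltonians, and a pair of functions on a four-torus whose profile function is
discontinuous at zero.
\end{abstract}
\maketitle

\section{Introduction}

Let $(W,\omega)$ be a symplectic manifold of dimension $2n$. Functions are
$C^\infty$ unless we say otherwise, and $\|\cdot\|$ is the uniform norm. The
Hamiltonian vector field of $H$ is given by $\omega(X_H,\cdot)=-dH$, its flow
is $\phi^t_H$, and
$$\{F,G\}=dG(X_F).$$
A cotangent bundle carries the form $\omega=d(p\,dq)$. The pair $(F,G)$ is
\emph{commuting} if $\{F,G\}=0$. We measure the distance between pairs by
$$d\big((F,G),(F',G')\big)=\max\big\{\|F-F'\|,\|G-G'\|\big\}.$$
For $s\geq 0$, let
$$\rho_{F,G}(s)=\inf\Big\{d\big((F,G),(F',G')\big):\|\{F',G'\}\|\leq s\Big\}.$$
This is the \emph{profile function} of Buhovsky, Entov and Polterovich
\cite{BEP}, except that they add the two norms instead of taking the larger
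one. The number $\rho_{F,G}(0)$ is the distance from $(F,G)$ to the commuting
pairs. If $0\leq F\leq 1$, then
$$\rho_{F,G}(0)\leq \tfrac12,$$
since the constant $\frac12$ commutes with $G$.

Halmos asked whether almost commuting Hermitian matrices of norm at most one
are close to commuting ones, uniformly in their size, and Lin \cite{Lin} proved
that they are. The corresponding question in classical mechanics is stated by
Zapolsky in \cite{Zap}. We write it in the following normalized form.

\begin{ques}
Let $W$ be closed and let $F_k,G_k:W\to[0,1]$. Does $\|\{F_k,G_k\}\|\to0$ imply
that $\rho_{F_k,G_k}(0)\to 0$?
\end{ques}

Zapolsky proved that the answer is yes for surfaces, where
$\rho_{F,G}(0)\leq C\|\{F,G\}\|^{1/2}$. His argument uses that in dimension two
the bracket is the Jacobian of $(F,G)$. To our knowledge the question has
remained open in higher dimensions. We answer it for all manifolds.

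\begin{theo}\label{t1}
Let $\dim W\geq4$ and let $U\subset W$ be open and nonempty. There is a function
$F:W\to[0,1]$, compactly supported in $U$, with the following property. For
every $\varepsilon>0$ there is $G:W\to[0,1]$, compactly supported in $U$, such
that
$$\|\{F,G\}\|\leq\varepsilon\qquad\text{and}\qquad\rho_{F,G}(0)=\tfrac12 .$$
More precisely, if $\delta>0$ and $d\big((F,G),(F',G')\big)\leq\frac12-\delta$,
then
\begin{equation}\label{main}
\|\{F',G'\}\|\geq\frac{\delta^2\varepsilon}{40\pi}.
\end{equation}
\end{theo}

\begin{rem}
Two continuous functions \emph{$C^0$-commute} in the sense of Cardin and Viterbo
\cite{CV} if they are uniform limits of smooth functions whose brackets tend to
zero. By \eqref{main}, the distance from $(F,G)$ to these pairs is also
$\frac12$.
\end{rem}

\begin{rem}
The obstruction is modelled on the work of Cui and Li \cite{CL} on commuting
Tonelli Hamiltonians (see also \cite{BT}, \cite{Zav}). They apply Stokes'
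formula to the surface swept out by the two flows, and so rearrange a broken
trajectory without changing its action. It follows that the Lax--Oleinik
semigroups commute and that their growth rates, Mather's $\alpha$-functions, add
up. From a commuting pair close to $(F,G)$ we will build two commuting
Hamiltonians on $T^*\T^n$ which have growth rate $0$, while their sum has growth
rate $1$. They are not convex, so we replace the minimum of the action by a
minimax, as in \cite{CV} and \cite{Vi2}.

Inequalities like the resulting Proposition \ref{p1} are known from \cite{EPZ},
\cite{BEP}, \cite{MVZ}, and we do not claim it as new. It is also well known
that long thin polydiscs embed into small balls \cite{Sc}. The new point is that
such a polydisc contains an obstruction to commutation which does not depend on
the ambient manifold.
\end{rem}

The function $F$ in Theorem \ref{t1} does not depend on $\varepsilon$, and
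little is required of it. Call a Hamiltonian $H$ \emph{stable} if
$\rho_{H,G_k}(0)\to0$ for every sequence $G_k:W\to[0,1]$ with
$\|\{H,G_k\}\|\to0$. An \emph{aperiodic arc} for $H$ is a compact smooth arc
$\gamma$ with $dH(\dot\gamma)>0$, such that the trajectory of each of its points
is defined for all time and is not periodic.

\begin{theo}\label{t2}
If $\dim W\geq 4$, then a Hamiltonian with an aperiodic arc is not stable. For a
closed connected Riemannian manifold $M$ of dimension at least two, the
Hamiltonian $|p|$ on the complement of the zero section in $T^*M$ is stable if
and only if all geodesics of $M$ are closed.
\end{theo}

Convexity does not help. Recall that a Hamiltonian on $T^*M$ is \emph{Tonelli}
if on each fiber it is superlinear and has positive definite Hessian.

\begin{theo}\label{t3}
Let $M$ be a closed manifold of dimension $n\geq2$. There are a Riemannian
metric on $M$ and a constant $c>0$ such that, for every $\varepsilon>0$, one can
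find Tonelli Hamiltonians $H_1,H_2$ with
$$\Big|H_i-\frac{|p|^2}{2}\Big|\leq 6n,\qquad
\frac12\,\mathrm{Id}\leq\frac{\partial^2H_i}{\partial p^2}\leq2\,\mathrm{Id},
\qquad\|\{H_1,H_2\}\|\leq\varepsilon,$$
for which no commuting pair $(H_1',H_2')$ on $\{|p|<6n\}$, convex or not,
satisfies $|H_1-H_1'|\leq c$ and $|H_2-H_2'|\leq c$ there.
\end{theo}

So far the pair changes with $\varepsilon$. The last result separates almost
commuting approximation from commuting approximation for a single pair.

\begin{theo}\label{t4}
There are a constant symplectic form on $\T^4$ and functions $F,G$ on $\T^4$
such that
$$\rho_{F,G}(s)\leq\frac12\quad\text{for all }s>0,\qquad\text{and}\qquad
\rho_{F,G}(0)\geq\frac1{\sqrt2}.$$
\end{theo}

\begin{rem}
By \cite{Zap}, there is no such jump on a closed surface. We do not know whether
every $C^0$-commuting pair of continuous functions on a closed manifold is a
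uniform limit of smooth commuting pairs. Our examples do not decide this.
\end{rem}

\section{Proof of Theorem 1}

We first work on $T^*\T^n$, where $\T^n=\R^n/\Z^n$, and we write $O$ for the zero
section. Let $K\in C_c^\infty([0,1]\times T^*\T^n)$. The action of a trajectory
$z:[0,1]\to T^*\T^n$ of $K$ is
$$\int_z p\,dq-\int_0^1K_t(z(t))\,dt .$$
Let $\Spec(K,q)$ be the set of actions of the trajectories with $z(0)\in O$ and
$z(1)\in T_q^*\T^n$. The only result of symplectic topology that we need is the
existence of the minimax solution, also called the graph selector. It goes back
to Sikorav, Chaperon \cite{Ch} and Viterbo \cite{Vi1}. For the form below, up to
sign conventions, see \cite{Oh1}, \cite{Oh2}.

\begin{lem}\label{l1}
Each set $\Spec(K,q)$ is nowhere dense in $\R$. To every $K$ one can assign a
Lipschitz function $u_K:\T^n\to\R$ so that

(a) $u_K(q)\in\Spec(K,q)$ for every $q$;

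(b) $\|u_K-u_{K'}\|\leq\int_0^1\|K_t-K_t'\|\,dt$;

(c) $(q,d_qu_K)\in\phi_K^1(O)$ for almost every $q$.
\end{lem}

The next lemma is the rearrangement step of \cite{CL}. We state it so that it
applies to any two flows. When they commute, it says that the surface $\sigma$
is isotropic.

\begin{lem}\label{l2}
Let $A,B\in C_c^\infty(T^*\T^n)$, let $z\in T^*\T^n$, and put
$\sigma(a,b)=\phi_A^a\phi_B^b(z)$. Then the form
$$\beta=\sigma^*(p\,dq)-(A\circ\sigma)\,da-B(z)\,db$$
on $\R^2$ is closed.
\end{lem}

\begin{proof}
Since $\partial_a\sigma=X_A\circ\sigma$, we have
$$\sigma^*\omega=\omega(X_A,\partial_b\sigma)\,da\wedge db
=-\partial_b(A\circ\sigma)\,da\wedge db=d\big((A\circ\sigma)\,da\big).$$
The last term of $\beta$ has a constant coefficient.
\end{proof}

Let $q_+=(0,0,\dots,0)$ and $q_-=(\frac12,0,\dots,0)$ in $\T^n$.

\begin{prop}\label{p1}
Let $A,B\in C_c^\infty(T^*\T^n)$ be supported in $\{|p_1|\leq R\}$. Assume that

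$\bullet$ $A=0$ in a neighborhood of the fiber over $q_-$;

$\bullet$ $B=0$ in a neighborhood of the fiber over $q_+$;

$\bullet$ $A+B=1$ in a neighborhood of $O$.

\noindent Then $\|\{A,B\}\|\geq 1/R$.
\end{prop}

\begin{proof}
Consider first the Hamiltonian $RB$. A trajectory that ends over $q_+$ is
constant and has zero action, so $u_{RB}(q_+)=0$. The set $\phi_B^R(O)$ lies in
$O\cup\supp B$. Hence $|\partial u_{RB}/\partial q_1|\leq R$ almost everywhere, by
Lemma \ref{l1}(c). As $u_{RB}$ is Lipschitz, this gives
\begin{equation}\label{e1}
|u_{RB}(q_-)|\leq R/2 .
\end{equation}

For $0\leq s\leq R$, let
$$K^s_t=sA+R\,B\circ\phi_A^{-st}.$$
The flow of $K^s$ is $\phi_A^{st}\phi_B^{Rt}$. Take a trajectory of $K^s$ from a
point $z\in O$ to the fiber over $q_-$. In the notation of Lemma \ref{l2} it is
$t\mapsto\sigma(st,Rt)$. Since $B$ is constant along its own flow, the action of
this trajectory is the integral of $\beta$ over the segment from $(0,0)$ to
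$(s,R)$. By Stokes' formula we may integrate instead along the broken line
$$(0,0)\to(0,R)\to(s,R).$$
The first side contributes the action of the trajectory of $RB$ which starts at
$z$. The second side is mapped by $\sigma$ to a trajectory of $A$ that ends over
$q_-$. This trajectory is constant and $A$ vanishes on it, so it contributes
nothing. In particular $\phi_B^R(z)$ lies over $q_-$. Therefore
$$\Spec(K^s,q_-)\subset\Spec(RB,q_-).$$
By Lemma \ref{l1}, the function $s\mapsto u_{K^s}(q_-)$ is continuous and takes
its values in a nowhere dense set. So it is constant, and
\begin{equation}\label{e2}
u_{K^R}(q_-)=u_{K^0}(q_-)=u_{RB}(q_-).
\end{equation}

Finally, the trajectories of $R(A+B)$ which start on $O$ are constant and have
action $-R$. Thus $u_{R(A+B)}\equiv-R$. Moreover,
$$\|K_t^R-R(A+B)\|=R\,\|B\circ\phi_A^{-Rt}-B\|\leq R^2t\,\|\{A,B\}\|.$$
By Lemma \ref{l1}(b),
\begin{equation}\label{e3}
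|u_{K^R}(q_-)+R|\leq\tfrac12R^2\|\{A,B\}\|.
\end{equation}
Combining \eqref{e1}, \eqref{e2} and \eqref{e3}, we get
$R\leq\frac12R+\frac12R^2\|\{A,B\}\|$.
\end{proof}

Next we transfer this inequality to an arbitrary symplectic manifold. For
$\tau>0$, let
$$E(\tau)=\big\{(x,y)\in\R^2:(x/\tau)^2+y^2<9\big\},$$
with the form $dy\wedge dx$. Fix a function $\chi:\R\to[0,1]$, compactly
supported in $(1,3)$, with $\chi(2)=1$ and $|\chi'|\leq2$.

\begin{defi}
A \emph{box of length $T$} is an open set $\Omega\subset W$ together with
symplectic coordinates $(x_1,y_1,\dots,x_n,y_n)$ that identify it with
$$E(\tau_1)\times\dots\times E(\tau_n),\qquad \tau_1=T,\quad
\tau_2=\dots=\tau_n=\mu,$$
for some $\mu>0$. On $\Omega$ we put
$$r_i=\sqrt{(x_i/\tau_i)^2+y_i^2},\qquad G_\Omega=\prod_{i=1}^n\chi(r_i),$$
and we extend $G_\Omega$ by zero to $W$.
\end{defi}

The function $G_\Omega$ is smooth, has compact support in $\Omega$, and takes
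values in $[0,1]$. Since $|\partial r_1/\partial x_1|\leq1/T$, we have
\begin{equation}\label{e4}
\Big|\frac{\partial G_\Omega}{\partial x_1}\Big|\leq\frac2T .
\end{equation}
Neither this estimate nor the next one depends on $\mu$.

\begin{prop}\label{p2}
Let $\Omega$ be a box of length $T$, let $\delta>0$, and let $f,g$ be functions
on $\Omega$ such that
\begin{align*}
f&\geq\delta\ \text{ where } y_1\geq1,& f&\leq-\delta\ \text{ where } y_1\leq-1,\\
g&\geq\delta\ \text{ where } G_\Omega=1,& g&\leq-\delta\ \text{ where } G_\Omega=0.
\end{align*}
Then
$$\sup_\Omega|\{f,g\}|\geq\frac{\delta^2}{20\pi T}.$$
\end{prop}

\begin{proof}
Let $\Omega_0=\{1<r_i<3\text{ for all }i\}$. On $\Omega_0$ define $q_i\in\R/\Z$
and $p_i\in\R$ by
$$x_i=\tau_ir_i\sin2\pi q_i,\qquad y_i=r_i\cos2\pi q_i,\qquad
p_i=\pi\tau_i(r_i^2-4).$$
Then $dy_i\wedge dx_i=dp_i\wedge dq_i$. So we may regard $\Omega_0$ as an open
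subset of $T^*\T^n$. It lies in $\{|p_1|\leq5\pi T\}$, and it contains $O$, which
is the torus $\{r_1=\dots=r_n=2\}$.

Choose $\eta:\R\to[0,1]$ with $\eta=0$ on $(-\infty,-\delta/2]$, $\eta=1$ on
$[\delta/2,\infty)$ and $|\eta'|\leq2/\delta$. Put
$$A=\eta(g)\,\eta(f),\qquad B=\eta(g)\big(1-\eta(f)\big).$$
Both functions vanish wherever $G_\Omega$ does. Hence they have compact support
in $\Omega_0$, and we extend them by zero to $T^*\T^n$.

On $O$ we have $G_\Omega=1$, so $A+B=\eta(g)=1$ near $O$. At a point of
$\Omega_0$ over $q_-$ we have $y_1=-r_1<-1$, so $A=0$ near that point. At a point
of $\Omega_0$ over $q_+$ we have $y_1=r_1>1$, so $B=0$ near that point. The other
points of these two fibers lie outside both supports. Proposition \ref{p1} now
gives $\|\{A,B\}\|\geq1/(5\pi T)$. On the other hand,
$$|\{A,B\}|=|\{A,\eta(g)\}|=\big|\eta(g)\eta'(f)\eta'(g)\{f,g\}\big|
\leq\frac4{\delta^2}|\{f,g\}|$$
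on $\Omega_0$, and the proposition follows.
\end{proof}

It remains to find long boxes. This is where we need $n\geq2$: the volume of a
box can then be kept small by decreasing $\mu$.

\begin{lem}\label{l3}
Let $n\geq2$ and let $\gamma:[-3,3]\to W$ be an aperiodic arc for $H$ with
$H(\gamma(e))=e$. Then for every $T>0$ there is a box of length $T$ on which
$H=y_1$.
\end{lem}

\begin{proof}
Extend $\gamma$ slightly beyond its ends, keeping $H(\gamma(e))=e$. It is an
embedded arc, and $\omega(\dot\gamma,X_H)=dH(\dot\gamma)=1$. Choose a
hypersurface $S\supset\gamma$ whose tangent spaces along $\gamma$ are the kernels
of $\omega(\dot\gamma,\cdot)$. Near $\gamma$ the field $X_H$ is transverse to $S$.
So there is a function $\zeta$ near $\gamma$ with $\zeta|_S=0$ and
$d\zeta(X_H)=1$. Let $Y=X_{-\zeta}$ and let $\psi^e$ be its local flow. Then
$$d\zeta(Y)=0,\qquad dH(Y)=\omega(Y,X_H)=d\zeta(X_H)=1.$$
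Along $\gamma$ we have $d\zeta=\omega(\dot\gamma,\cdot)$, so $\gamma$ is a
trajectory of $Y$.

Since $\{H,\zeta\}=1$, the set $\{\zeta=H=0\}$ is a symplectic submanifold of
dimension $2n-2$ near $\gamma(0)$. Let $\iota$ be a Darboux parametrization of it
with $\iota(0)=\gamma(0)$. The map
$$\Psi(x_1,y_1,z)=\phi_H^{x_1}\psi^{y_1}(\iota(z))$$
is defined near the compact set $\Pi=[-3T,3T]\times[-3,3]\times\{0\}$, and
$H\circ\Psi=y_1$.

At the points with $x_1=0$, its differential sends $\partial_{x_1}$ to $X_H$ and
$\partial_{y_1}$ to $Y$. It sends the $z$-directions symplectically onto
$\ker dH\cap\ker d\zeta$, which is the $\omega$-orthogonal complement of $X_H$
and $Y$. So $\Psi$ is symplectic at these points. As $\phi_H^{x_1}$ preserves
$\omega$, it is symplectic near all of $\Pi$.

The map $\Psi$ is injective on $\Pi$, because different values of $y_1$ give
different energies and no point of $\gamma([-3,3])$ is periodic. A local
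diffeomorphism which is injective on a compact set is injective near that set.
Finally, $E(\mu)$ is linearly symplectomorphic to the round disc of radius
$3\sqrt\mu$. So for small $\mu$ the map $\Psi$ yields the required box.
\end{proof}

We can now construct the functions. Take a Darboux ball in $U$, with standard
complex coordinates $z_1,\dots,z_n$, and let
$$Q=\sum_{j=1}^n\lambda_j|z_j|^2,\qquad H=4-Q.$$
Here $\lambda_2/\lambda_1$ is irrational, and the $\lambda_j>0$ are so large that
$\{Q\leq8\}$ is a compact subset of the ball. The part $\{1\leq Q\leq7\}$ of the
ray through $(1,1,0,\dots,0)$, parametrized by $H$, is an aperiodic arc as in
Lemma \ref{l3}.

Choose $\vartheta:\R\to[0,1]$ with $\vartheta=0$ on $(-\infty,-1]$, $\vartheta=1$
on $[1,\infty)$ and $|\vartheta'|\leq1$. Let $F=\vartheta(H)$, extended by zero
outside the ball. Given $\varepsilon$, apply Lemma \ref{l3} inside the ball with
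$T=2/\varepsilon$, and let $G=G_\Omega$. On $\Omega$ we have
$$\{F,G\}=\vartheta'(y_1)\frac{\partial G_\Omega}{\partial x_1},$$
and elsewhere the bracket vanishes. So $\|\{F,G\}\|\leq\varepsilon$ by
\eqref{e4}.

If $d\big((F,G),(F',G')\big)\leq\frac12-\delta$, then $f=F'-\frac12$ and
$g=G'-\frac12$ satisfy the hypotheses of Proposition \ref{p2}. This gives
\eqref{main}, and hence $\rho_{F,G}(0)=\frac12$. The proof of Theorem \ref{t1} is
complete.

\section{Proof of Theorem 2}

Suppose that $H$ has an aperiodic arc, and let $[h-3\ell,h+3\ell]$ be the range
of $H$ on it. Apply Lemma \ref{l3} to $(H-h)/\ell$. For every $T$ we obtain a box
$\Omega$ of length $T$ on which $H=h+\ell y_1$. By \eqref{e4},
$$\|\{H,G_\Omega\}\|\leq 2\ell/T.$$
If $\|H-F'\|<\ell$ and $\|G_\Omega-G'\|<\frac12$, then Proposition \ref{p2}
applies to $f=(F'-h)/\ell$ and $g=G'-\frac12$ with some $\delta>0$. So $F'$ and
$G'$ do not commute. Hence $\rho_{H,G_\Omega}(0)\geq\min\{\ell,\frac12\}$ for
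every $T$, and $H$ is not stable.

Now let $H=|p|$. If the geodesic determined by a covector $(q,p)$ is not closed,
then $e\mapsto(q,ep)$, $1\leq e\leq2$, is an aperiodic arc, and $H$ is not stable.

If all geodesics are closed, then by Wadsley's theorem \cite{Wa} they have a
common period $L$, so that $\phi_H^L$ is the identity. For any $G$, the average
$$G'=\frac1L\int_0^LG\circ\phi_H^t\,dt$$
commutes with $H$ and satisfies $\|G-G'\|\leq L\|\{H,G\}\|$. So $H$ is stable,
which finishes the proof of Theorem \ref{t2}.

\begin{rem}
Let $W$ be closed and connected, with $\dim W\geq4$. Suppose that $H$ is
nonconstant and that its nonconstant periodic trajectories lie in a countable
union of surfaces. Take a short segment in a chart, transverse to the levels of
$H$. Since $2+1<\dim W$, almost every small translate of it misses these
surfaces, and is therefore an aperiodic arc. So $H$ is not stable.
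\end{rem}

\section{Proof of Theorem 3}

Embed the product of a circle and an $(n-1)$-ball in a chart of $M$, and choose a
metric on $M$ that is the flat product metric there. This region contains
embedded geodesic segments of any length, namely helices of small slope. Hence,
given $T$, for small $\mu$ there is an isometrically embedded Euclidean tube
$$\big\{|q_1|\leq3T,\ |q_i|\leq3\mu\text{ for }i\geq2\big\}\subset M.$$
Choose a potential $V:M\to[0,5n]$ which equals $\sum_{i\geq2}q_i^2/(2\mu^2)$ on
the tube. This is possible, as the sum is at most $9(n-1)/2$ there. Let
$$H_1=\tfrac12|p|^2+V(q).$$

The coordinates
$$x_i=q_i\ \ (i\geq1),\qquad y_1=p_1-3n,\qquad y_i=p_i\ \ (i\geq2)$$
define a box $\Omega$ of length $T$ over the tube. It lies in $\{|p|<6n\}$, and on
it
\begin{equation}\label{e5}
H_1=\tfrac12(y_1+3n)^2+\tfrac12\sum_{i\geq2}r_i^2 .
\end{equation}
The function $G_\Omega$ is a fixed compactly supported function of the variables
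$x_i/\tau_i$ and $y_i$. So its fiberwise Hessian is bounded in norm by a constant
$C\geq1$ that depends only on $n$. Put
$$\kappa=\frac1{2C},\qquad H_2=H_1+\kappa G_\Omega,\qquad c=\frac\kappa8 .$$
Then $H_1$ and $H_2$ are Tonelli and satisfy the first two bounds of the theorem.
By \eqref{e5}, the functions $y_1,r_2^2,\dots,r_n^2$ commute with $H_1$ on
$\Omega$. Therefore
$$|\{H_1,H_2\}|=\kappa\Big|(y_1+3n)\frac{\partial G_\Omega}{\partial x_1}\Big|
\leq\frac{6(n+1)}T$$
on $\Omega$, and the bracket vanishes elsewhere. This is at most $\varepsilon$
when $T$ is large.

Let $h=\frac12(3n+1)^2-1$. On $\Omega\cap\{y_1\geq1\}$ we have $H_1\geq h+1$. On
$\Omega\cap\{y_1\leq-1\}$ we have
$$H_1\leq\tfrac12(3n-1)^2+\tfrac92(n-1)\leq h-1.$$
Suppose that $|H_i-H_i'|\leq c$ on $\Omega$ for $i=1,2$. Then
$$f=H_1'-h,\qquad g=\frac{H_2'-H_1'}\kappa-\frac12$$
satisfy the hypotheses of Proposition \ref{p2} with $\delta=\frac14$. So
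$\{H_1',H_2'\}=\kappa\{f,g\}$ does not vanish identically on $\Omega$. This
proves Theorem \ref{t3}.

\section{Proof of Theorem 4}

Here we use the isotropy of the surfaces swept out by commuting flows directly.
The components of a regular level set of a commuting pair on $\T^4$ are tori of
zero symplectic area. We will construct a set which no such torus can link.

We need two results on $3$-manifolds. Call a compact connected orientable
$3$-manifold \emph{excellent} if it is Haken, boundary-irreducible and not a
ball, and all its properly embedded incompressible annuli and tori are boundary
parallel.

$\bullet$ (Myers \cite{My}.) In a compact connected orientable $3$-manifold with
no sphere in its boundary, every properly embedded arc is homotopic, with fixed
ends, to a properly embedded arc with excellent exterior.

$\bullet$ (Thurston \cite{Th}.) The interior of an excellent manifold has a
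complete hyperbolic metric. In particular the manifold is aspherical, its
fundamental group is torsion free, and every subgroup isomorphic to $\Z^2$ is
conjugate into the fundamental group of a boundary torus.

Let $P=\T^2\times(-\frac14,\frac34)$, with coordinates $(x_2,x_3,t)$.

\begin{lem}\label{l4}
There is a compact handlebody $Z_0\subset\T^2\times(0,\frac12)$ such that

(a) the homomorphism $\pi_1(Z_0)\to\pi_1(P)$ is trivial;

(b) a continuous map $\T^2\to P\setminus Z_0$ which is null-homologous in $P$ is
null-homologous in $P\setminus Z_0$.
\end{lem}

\begin{proof}
Let $N_0=\T^2\times[0,\frac12]$. Inside a small ball in the interior of $N_0$,
take a solid torus $D$ and an arc properly embedded in
$N_0\setminus\operatorname{int}D$ with both ends on $\partial D$. By Myers'
theorem we can replace the arc by a homotopic one whose exterior $N$ in
$N_0\setminus\operatorname{int}D$ is excellent. Let $Z_0$ be the union of $D$ and
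a regular neighborhood of the new arc. It is a handlebody of genus two and
satisfies (a). The set $P\setminus Z_0$ is homotopy equivalent to $N$. The only
tori in $\partial N$ are the two components of $\partial N_0$.

Consider a map $\T^2\to N$ that is null-homologous in $N_0$. The image of
$\pi_1(\T^2)$ is trivial, infinite cyclic, or isomorphic to $\Z^2$. In the first
two cases the map factors up to homotopy through a circle, since $N$ is
aspherical, and so it is null-homologous in $N$. In the last case it is homotopic
to a map of nonzero degree onto a component of $\partial N_0$. Such a map is not
null-homologous in $N_0$, so this case does not occur.
\end{proof}

Let $1,\nu_2,\nu_3$ be rationally independent. On $\T^4$, with coordinates
$(x_1,x_2,x_3,t)$, take the symplectic form
$$\omega=dt\wedge dx_1+dx_2\wedge dx_3+\nu_2\,dx_3\wedge dx_1
+\nu_3\,dx_1\wedge dx_2 .$$
The Hamiltonian vector field of the coordinate $t$ is
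$\partial_{x_1}+\nu_2\partial_{x_2}+\nu_3\partial_{x_3}$. Put
$$Z=\T^1\times Z_0,\qquad Z'=\{t=\tfrac34\},$$
so that $\T^4\setminus Z'=\T^1\times P$. We identify a pair of real functions with
one complex function, and speak of its bracket accordingly.

We begin with the almost commuting pairs. By Lemma \ref{l4}(a), there are real
functions $\xi_2,\xi_3$ on $\T^4$, with compact support in $\{0<t<\frac12\}$,
such that $\xi_j=x_j$ modulo $1$ near $Z$. Choose $b:\R/\Z\to[0,1]$ with $b=1$ on
$[0,\frac12]$ and $b=0$ near $\frac34$. For $m=(m_2,m_3)\in\Z^2$, let
$$\theta_m=x_1+m_2(x_2-\xi_2)+m_3(x_3-\xi_3),\qquad
\Phi_m=b(t)e^{2\pi i\theta_m}+1-b(t).$$
Then $|\Phi_m|\leq1$. On $\{0<t<\frac12\}$ the map $\Phi_m$ takes values in a
circle, so its bracket is zero there. Outside the supports of $\xi_2,\xi_3$ it is
a fixed function of $t$ and $x_1+m_2x_2+m_3x_3$. Hence
$$\|\{\operatorname{Re}\Phi_m,\operatorname{Im}\Phi_m\}\|
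\leq C\,|1+m_2\nu_2+m_3\nu_3|,$$
with $C$ independent of $m$. The right side can be made arbitrarily small, because
$\nu_2\Z+\nu_3\Z$ is dense in $\R$.

There is a neighborhood of $Z\cup Z'$ on which $\Phi_m$ does not depend on $m$: it
equals $e^{2\pi ix_1}$ near $Z$ and $1$ near $Z'$. Let $k:\T^4\to[0,1]$ be
supported in this neighborhood, with $k=1$ on $Z\cup Z'$. Then
$$\Phi=F+iG=k\Phi_m$$
does not depend on $m$, and $|\Phi-\frac12\Phi_m|\leq|k-\frac12|\leq\frac12$. This
shows that $\rho_{F,G}(s)\leq\frac12$ for every $s>0$.

Now suppose that $\Phi'=F'+iG'$ is a commuting pair at distance less than
$1/\sqrt2$ from $\Phi$. Then $|\Phi'-\Phi|<1$. By Sard's theorem there is a
regular value $w$ of $\Phi'$ so small that
\begin{equation}\label{e6}
|\Phi'-w-\Phi|<1 .
\end{equation}
As $|\Phi|=1$ on $Z\cup Z'$, the level $\{\Phi'=w\}$ misses this set. Its tangent
planes are spanned by $X_{F'}$ and $X_{G'}$. So it is a finite union of tori on
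which $\omega$ vanishes, and we co-orient them by $\Phi'$.

Let $\gamma$ be an arc in $\T^2\times(-\frac14,\frac34]$ from a point of $Z_0$ to
$\{t=\frac34\}$. By \eqref{e6}, the function $\Phi'-w$ has winding number $1$
along one boundary circle of the cylinder $\T^1\times\gamma$, and winding number
$0$ along the other. So the intersection number of the cylinder with
$\{\Phi'=w\}$ is $\pm1$. Hence some component $L$ of this level satisfies
\begin{equation}\label{e7}
L\cdot(\T^1\times\gamma)\neq0 .
\end{equation}

The torus $L$ lies in $\T^1\times P$ and $\int_L\omega=0$. The periods of $\omega$
on a basis of $H_2(\T^1\times P;\Z)$ are $1,\nu_2,\nu_3$, which are rationally
independent. So $L$ is null-homologous in $\T^1\times P$. Its projection to $P$
avoids $Z_0$ and is null-homologous in $P$. By Lemma \ref{l4}(b), the projection
bounds a chain in $P\setminus Z_0$. This chain avoids both ends of $\gamma$, so the
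projection has intersection number zero with $\gamma$. Up to sign, that number is
the left side of \eqref{e7}, which is a contradiction.

Therefore $\rho_{F,G}(0)\geq1/\sqrt2$, and the proof of Theorem \ref{t4} is
complete.

\end{document}
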